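\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lemma}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{coro}[teor]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teor]{Definition}
\newtheorem{remark}[teor]{Remark}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\OK{\mathcal{O}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Nm}{N}

\title{Elliptic curves over $\Q$ with prescribed elementary\\ $5$-primary Tate--Shafarevich group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
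\maketitle

\begin{abstract}
For every $n\geq 0$ we construct infinitely many elliptic curves over $\Q$ of rank zero whose Tate--Shafarevich group has $5$-primary part exactly $(\Z/5\Z)^{2n}$. We prove the analogous statement in Selmer corank one. The curves are quotients of curves with a rational point of order $5$. We express their Cassels--Tate pairing through Frobenius elements in a fixed Heisenberg extension, and we prescribe these elements using the Gowers uniformity of the primes.

\medskip
\noindent\textbf{Keywords:} Elliptic curves, Tate--Shafarevich groups, Cassels--Tate pairing, Gowers norms.
\end{abstract}

\section{Introduction}

This paper concerns the structure of the Tate--Shafarevich group $\Sha(E)$ of an elliptic curve $E$ over $\Q$. By a theorem of Cassels \cite{Cas62}, if the $p$-primary part $\Sha(E)[p^\infty]$ is finite, then it has the form $A\times A$. The heuristics of Delaunay \cite{Del01} and of Bhargava, Kane, Lenstra, Poonen and Rains \cite{BKLPR} predict that every finite abelian $p$-group of this form occurs. The first case to consider is that of elementary groups: given $p$, is every group $(\Z/p\Z)^{2n}$ equal to $\Sha(E)[p^\infty]$ for some $E$ over $\Q$?

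The classical results in this direction are lower bounds. Cassels \cite{Cas64} proved that the dimension of $\Sha(E)[p]$ is unbounded for $p=3$, B\"olling \cite{Bol75} for $p=2$ and Fisher \cite{Fis01} for $p=5$. Matsuno \cite{Mat07} treated all $p\leq 7$ and $p=13$. For arbitrary $p$ there are results over larger fields \cite{Klo05} and in higher dimension \cite{FS22}. These constructions exhibit many elements of order $p$, but they do not identify the group.

For $p=2$ the question is answered by the work of Smith \cite{Smi17} on $2^\infty$-Selmer groups of quadratic twists. His method uses the fact that quadratic twisting preserves $E[2]$. An elliptic curve over $\Q$ has no automorphism of prime order $p\geq 5$, so there are no such twists at these primes. To our knowledge the question has remained open for every $p\geq 5$. We answer it for $p=5$.

\bigskip
\noindent\textbf{Theorem~\ref{thm:rank0}.} \textit{For every $n\geq 0$ there are infinitely many semistable elliptic curves $E$ over $\Q$, with distinct $j$-invariants, such that $E(\Q)$ is finite and $\Sha(E)[5^\infty]\simeq(\Z/5\Z)^{2n}$.}
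\bigskip

The same construction works in odd parity. We write $s(E)$ for the corank of the $5^\infty$-Selmer group, and $\Sha_0(E)$ for the quotient of $\Sha(E)[5^\infty]$ by its maximal divisible subgroup.

\bigskip
\noindent\textbf{Theorem~\ref{thm:rank1}.} \textit{For every $n\geq 0$ there are infinitely many semistable elliptic curves $E$ over $\Q$, with distinct $j$-invariants, such that $s(E)=1$ and $\Sha_0(E)\simeq(\Z/5\Z)^{2n}$.}
\bigskip

Both theorems are unconditional. The proof also gives infinitely many curves with $E(\Q)\simeq\Z/5\Z$ (Corollary~\ref{coro:torsion}). It does not prescribe groups with elements of order $25$, and it does not cover $p=7$ (Remark~\ref{remark:limits}).

We work in the family of curves with a point of order $5$, whose discriminant is $a^5b^5(a^2-11ab-b^2)$. Fisher \cite{Fis01} described the Selmer groups of the associated $5$-isogenies in terms of the prime factors of this number. To determine the whole $5$-primary part of $\Sha$, we must also make the Cassels--Tate pairing as nondegenerate as possible. We show that this follows from Frobenius conditions, in a fixed non-abelian extension, on the primes dividing $a^2-11ab-b^2$. Governing a pairing by such an extension is an idea that goes back to R\'edei \cite{Red39}, and it was used for quadratic twists by Smith \cite{Smi16} and Morgan \cite{Mor23}.

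We therefore need to control two linear forms and a quadratic form at once. Prime patterns have been combined with descent by Koymans and Pagano \cite{KP24} and Zywina \cite{Zyw26}, among others. Simultaneous prime values of linear forms and a definite quadratic form were obtained by Green and Sawhney \cite{GS24} and by Achenjang and Woo \cite{AW26}. Their theorems do not apply here, since our form is indefinite and our conditions are not congruences. We follow them in reducing a bilinear sum to a Gowers norm. However, we ask for the quadratic form to have one large prime factor and one of logarithmic size. A single use of the Cauchy--Schwarz inequality in the manner of K\'atai \cite{Kat86}, as applied to quadratic forms by Frantzikinakis and Host \cite{FH17}, then leads to a $U^3$ estimate of Leng \cite{Len22}.

Section~\ref{section:prelim} collects the results we quote, and Section~\ref{section:descent} contains the local computations. In Section~\ref{section:heisenberg} we construct the Heisenberg extension and define \textit{admissible pairs} $(a,b)$. We compute the Tate--Shafarevich groups for such pairs in Section~\ref{section:pairing} and prove that they exist in Section~\ref{section:existence}. The main theorems are deduced in Section~\ref{section:applications}.

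\section{Preliminaries}\label{section:prelim}

Let $G:=\Gal(\overline{\Q}/\Q)$ and let $\omega:G\to\F_5^\times$ be the cyclotomic character. We write $\F_5(i)$ for $\F_5$ with the action $\omega^i$. We fix a primitive fifth root of unity $\zeta$ and use it to identify $\mu_5$ with $\F_5(1)$. For each place $v$, we let $G_v\subset G$ be a decomposition group, which we are free to choose.

\subsection{Selmer groups and the Cassels--Tate pairing}

Let $E$ be an elliptic curve over $\Q$. The group $\Sha_0(E)$ is finite, and the Cassels--Tate pairing on it is alternating and nondegenerate \cite{Cas62}. In particular, the last term is even in the formula
\begin{equation}\label{eq:dimension}
\dim\Sel^5(E)=\dim E(\Q)[5]+s(E)+\dim\Sha_0(E)[5].
\end{equation}

Assume that $T\in E(\Q)$ has order $5$. Let $\phi:E\to E':=E/\langle T\rangle$ be the quotient map and $\hat\phi$ its dual. We identify $\langle T\rangle$ with $\F_5$ and, by the Weil pairing, $\ker\hat\phi$ with $\mu_5$. This gives
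$$0\longrightarrow\F_5\longrightarrow E[5]\stackrel{\phi}{\longrightarrow}\mu_5\longrightarrow 0.$$

Let $W_v\subset H^1(G_v,E[5])$ be the image of the local Kummer map. We denote its preimage in $H^1(G_v,\F_5)$ by $W_v^\phi$ and its image in $H^1(G_v,\mu_5)=\Q_v^\times/\Q_v^{\times5}$ by $W_v^{\hat\phi}$. These two groups are orthogonal complements under local Tate duality. They define the Selmer groups $\Sel^\phi(E)\subset H^1(G,\F_5)$ and $\Sel^{\hat\phi}(E')\subset\Q^\times/\Q^{\times5}$, and there are exact sequences
\begin{gather}
\Sel^\phi(E)\longrightarrow\Sel^5(E)\longrightarrow\Sel^{\hat\phi}(E'),\label{eq:selmer}\\
E(\Q)\stackrel{\delta}{\longrightarrow}\Sel^{\hat\phi}(E')\longrightarrow\Sha(E')[\hat\phi]\longrightarrow 0.\label{eq:sha}
\end{gather}

We use the cochain description of the pairing given by Morgan and Smith.

\begin{teor}[{\cite[Thm.~1.3, Def.~3.2, \S6]{MS21}}]\label{thm:CT}
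Let $\kappa,\kappa'$ be cocycles representing $x,x'\in\Sel^{\hat\phi}(E')$. Choose a cochain $f\in C^1(G,E[5])$ lifting $\kappa$ and a cochain $\nu\in C^2(G,\overline{\Q}^\times)$ with $d\nu=df\cup\kappa'$. For each $v$, choose a cocycle $\xi_v\in Z^1(G_v,E[5])$ lifting $\kappa$ whose class lies in $W_v$. Then
$$\langle x,x'\rangle:=\sum_v\inv_v\big((f-\xi_v)\cup\kappa'-\nu\big)$$
is, up to normalization, the pullback of the Cassels--Tate pairing on $\Sha(E')$. It is alternating, and its kernel is the image of $\Sel^5(E)$.
\end{teor}

\subsection{Gowers norms}

For a function $g$ on $\Z/N\Z$, we write $\|g\|_{U^3}$ for the normalized Gowers norm. It is unchanged by translation, by reflection and by multiplication with an additive character. We need the generalized von Neumann inequality in the following form.

\begin{lemma}[{\cite[Thm.~2.3]{GW10}}]\label{lemma:neumann}
Let $N$ be prime and let $\psi_1,\dots,\psi_4:(\Z/N\Z)^2\to\Z/N\Z$ be affine forms with pairwise independent linear parts. For all functions $g_1,\dots,g_4$ and each index $i$,
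$$\Big|\sum_{x,y}\prod_{j=1}^4g_j(\psi_j(x,y))\Big|\leq N^2\,\|g_i\|_{U^3}\prod_{j\neq i}\|g_j\|_\infty.$$
\end{lemma}

Let $\Lambda$ be the von Mangoldt function. For $R>1$, put $\Lambda_R(k):=\prod_{p<R}(1-1/p)^{-1}$ if $k$ has no prime factor below $R$, and $\Lambda_R(k):=0$ otherwise. We extend both to even functions on $\Z$ which vanish at $0$.

\begin{teor}[\cite{Len22}]\label{thm:leng}
Let $R=\exp((\log M)^{1/10})$ and $4M\leq N\leq 8M$. Regard $(\Lambda-\Lambda_R)1_{[1,M]}$ as a function on $\Z/N\Z$. Then its $U^3$ norm is $O_A((\log M)^{-A})$ for every $A>0$.
\end{teor}

\section{Curves with a point of order $5$}\label{section:descent}

We determine the local conditions in our family. The description of $W_v^{\hat\phi}$ is due to Fisher \cite{Fis01}. We include the proof because we also need $W_v$ itself.

Let $a,b$ be nonzero coprime integers with $5\mid b$, and put $D(a,b):=a^2-11ab-b^2$. On the curve
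$$E_{a,b}:\ y^2+(b-a)xy-ab^2y=x^3-abx^2$$
the point $T=(0,0)$ has order $5$. The invariants of this equation are
$$\Delta=a^5b^5D(a,b),\qquad c_4=a^4-12a^3b+14a^2b^2+12ab^3+b^4.$$
The integers $ab$ and $D(a,b)$ are coprime, and $c_4\equiv 5a^2b^2\bmod D(a,b)$. Thus $c_4$ is prime to $\Delta$, so the equation is minimal and $E=E_{a,b}$ is semistable.

\begin{lemma}\label{lemma:local}
The following hold.
\begin{enumerate}[a)]
\item If $p\mid ab$, then $E[5]=\langle T\rangle\oplus C$ as a $G_p$-module, with $W_p=H^1(G_p,C)$. Hence $W_p^{\hat\phi}=\Q_p^\times/\Q_p^{\times5}$. If $v_p(ab)=1$, then $\delta(T)$ has nonzero valuation modulo $5$ at $p$.
\item If $q\mid D(a,b)$ and $q\equiv 1\bmod 5$, then $W_q^{\hat\phi}$ is trivial.
\item For every other prime $\ell$ we have $W_\ell^{\hat\phi}=\Z_\ell^\times/\Z_\ell^{\times5}$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a prime $p$ of split multiplicative reduction, write $E(\overline{\Q}_p)=\overline{\Q}_p^\times/q_E^{\Z}$ and let $C\subset E[5]$ be the image of $\mu_5$. The point represented by $x\in\Q_p^\times$ has Kummer cocycle $\sigma\mapsto\sigma(x^{1/5})/x^{1/5}\in C$. Therefore $W_p$ is the image of $H^1(G_p,C)$.

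a) The reduction is $y^2+(b-a)xy=x^3$, which has a split node at $T$. Hence $T\notin C$, and $\phi$ maps $C$ isomorphically onto $\mu_5$. Some generator of $\langle T\rangle$ is represented by a fifth root of $q_E$ in $\Q_p$. This root has valuation $v_p(ab)$, which gives the last claim.

b) If $q\mid D(a,b)$, then $q\neq5$ and $T$ reduces to a smooth point of order $5$. The group of smooth points has order $q-1$ in the split case and $q+1$ otherwise. So the reduction is split if $q\equiv1\bmod5$, and then $C=\langle T\rangle$ is killed by $\phi$.

c) At primes of good reduction this is standard, since $5\mid b$. The remaining primes divide $D(a,b)$ and satisfy $\ell\equiv-1\bmod5$, so that $\Z_\ell^\times/\Z_\ell^{\times5}$ is trivial. The argument of b) applies over the unramified quadratic extension of $\Q_\ell$. Restriction to this extension is injective on $H^1(G_\ell,\mu_5)$, so $W_\ell^{\hat\phi}$ is trivial too.
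\end{proof}

\section{The Heisenberg extension}\label{section:heisenberg}

We construct the field which governs the pairing. From now on we fix an integer $r\geq1$ and a set $P=\{p_1,\dots,p_r\}$ of primes with $p_1=5$, $p_i>3$ and $p_i\not\equiv1\bmod5$. Let $G_P$ be the Galois group of the maximal extension of $\Q$ unramified outside $P\cup\{\infty\}$. We fix an embedding $\overline{\Q}\subset\mathbb{C}$ and let $\kappa_i\in Z^1(G_P,\F_5(1))$ be the Kummer cocycle of the real fifth root of $p_i$.

\begin{lemma}\label{lemma:H2}
We have $H^2(G_P,\F_5(2))=0$.
\end{lemma}

\begin{proof}
For $p\in P$, the group $H^2(G_p,\F_5(2))$ is dual to $H^0(G_p,\F_5(-1))$, which vanishes because $\zeta\notin\Q_p$. The real place contributes nothing. By Poitou--Tate duality \cite[I.4.10]{Mil06}, $H^2(G_P,\F_5(2))$ is then dual to the group of classes in $H^1(G_P,\F_5(-1))$ that are locally trivial at $P$. Restriction embeds this group in the group of everywhere unramified characters of $\Q(\zeta)$. As $\Q(\zeta)$ has class number $1$, it is zero.
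\end{proof}

For each $i<j$ we may therefore fix $\varepsilon_{ij}\in C^1(G_P,\F_5(2))$ with $d\varepsilon_{ij}=\kappa_i\cup\kappa_j$. Explicitly,
\begin{equation}\label{eq:epsilon}
\varepsilon_{ij}(\sigma\tau)=\varepsilon_{ij}(\sigma)+\omega(\sigma)^2\varepsilon_{ij}(\tau)-\omega(\sigma)\kappa_i(\sigma)\kappa_j(\tau).
\end{equation}
Let $H$ be the group of triples $(t,x,z)\in\F_5^\times\times\F_5^r\times\F_5^{r(r-1)/2}$ with the law
$$(t,x,z)(t',x',z')=\big(tt',\ x+tx',\ z+t^2z'-t(x_ix'_j)_{i<j}\big).$$
By (\ref{eq:epsilon}), $\rho:=(\omega,(\kappa_i),(\varepsilon_{ij})):G_P\to H$ is a homomorphism. We call the fixed field $\Omega$ of $\ker\rho$ the \textit{Heisenberg extension}. We put $K:=\Q(\sqrt5)\subset\Omega$ and $\iota:=(-1,0,0)\in H$.

\begin{lemma}\label{lemma:surjective}
The map $\rho$ is surjective, and the maximal abelian extension of $K$ in $\Omega$ is $\Q(\zeta)$.
\end{lemma}

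\begin{proof}
The $p_i$ are independent modulo fifth powers in $\Q(\zeta)$. Hence the image of $\rho$ contains an element $(1,x,*)$ for every $x$. The commutator of $(1,x,*)$ and $(1,x',*)$ is $(1,0,(x'_ix_j-x_ix'_j)_{i<j})$, and these elements generate the group of all $(1,0,z)$. Since $\omega$ is surjective, so is $\rho$.

The group $\Gal(\Omega/K)$ is given by $t=\pm1$, and conjugation by $\iota$ changes $x$ into $-x$. Its commutator subgroup is therefore the whole subgroup $t=1$, whose fixed field is $\Q(\zeta)$.
\end{proof}

We fix an alternating $r\times r$ matrix $(z_{ij})$ over $\F_5$ of rank $2\lfloor r/2\rfloor$. By Chebotarev's theorem, we may also fix a prime $q_0\notin P$ whose Frobenius class in $H$ contains $h_0:=(1,0,(z_{ij})_{i<j})$. Note that $q_0\equiv1\bmod5$ and that each $p_i$ is a fifth power modulo $q_0$. Finally, we put $b_0:=p_1\cdots p_r$.

\begin{defi}\label{def:admissible}
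A pair of integers $(a,b)$ is \textit{admissible} if
\begin{enumerate}[i)]
\item $|a|$ and $|b|/b_0$ are distinct primes not dividing $6b_0q_0$;
\item $a$ is not a fifth power modulo $q_0$;
\item $|D(a,b)|=q_0q_1q_2$, where $q_1,q_2$ are primes whose Frobenius class in $H$ contains $\iota$.
\end{enumerate}
\end{defi}

\section{Tate--Shafarevich groups of admissible pairs}\label{section:pairing}

In this section $(a,b)$ is admissible, $E=E_{a,b}$ and $E'=E/\langle T\rangle$. We find the Selmer groups of the two isogenies, then the pairing, and finally the groups $\Sha_0(E)$ and $\Sha_0(E')$.

\begin{lemma}\label{lemma:selmer}
We have $\Sel^\phi(E)=0$, and $p_1,\dots,p_r,\delta(T)$ is a basis of $\Sel^{\hat\phi}(E')$.
\end{lemma}

\begin{proof}
Since $q_1\equiv q_2\equiv-1\bmod5$, case b) of Lemma~\ref{lemma:local} occurs only at $q_0$. By that lemma and local duality, an element of $\Sel^\phi(E)$ is a character of order dividing $5$ which is unramified outside $q_0$ and trivial on the decomposition group at $|a|$. It is thus a Dirichlet character modulo $q_0$ that is trivial at $a$, and condition ii) forces it to be trivial.

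Again by Lemma~\ref{lemma:local}, $\Sel^{\hat\phi}(E')$ consists of the elements in the span of the $r+2$ primes dividing $ab$ that are fifth powers modulo $q_0$. By condition ii) it has dimension $r+1$. It contains the $p_i$. It also contains $\delta(T)$, which is not in their span because it has nonzero valuation at $|a|$.
\end{proof}

\begin{prop}\label{prop:pairing}
There is a nonzero $c_0\in\frac15\Z/\Z$ such that $\langle p_i,p_j\rangle=z_{ij}\,c_0$ for all $i,j$.
\end{prop}

\begin{proof}
Both sides are alternating, so we may assume $i<j$. Choose an $\F_5$-linear section $\lambda:\mu_5\to E[5]$ of $\phi$, and define the cocycle $\beta\in Z^1(G,\F_5(-1))$ by $\beta(\sigma):=\sigma\lambda\sigma^{-1}-\lambda$. For $f:=\lambda\circ\kappa_i$ we have $df=\beta\cup\kappa_i$, hence
$$df\cup\kappa_j=\beta\cup d\varepsilon_{ij}=-d(\beta\cup\varepsilon_{ij}).$$
By Theorem~\ref{thm:CT}, $\langle p_i,p_j\rangle=\sum_v\inv_v(\Gamma_v)$, where
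$$\Gamma_v:=(f-\xi_v)\cup\kappa_j+\beta\cup\varepsilon_{ij}\in Z^2(G_v,\mu_5).$$
The real place contributes zero. For the finite places there are four cases.

i) $v\nmid\Delta$. Then $v\notin P$, and $E[5]$ and the class of $\xi_v$ are unramified. All the cochains in $\Gamma_v$ factor through the quotient $\widehat{\Z}$ of $G_v$. As $H^2(\widehat{\Z},\mu_5)=0$, the invariant is zero.

ii) $v\mid ab$. By Lemma~\ref{lemma:local} a) there is a $G_v$-equivariant section $\lambda_v:\mu_5\to C$, and we may take $\xi_v=\lambda_v\circ\kappa_i$. Put $h:=\lambda-\lambda_v\in\F_5(-1)$. On $G_v$ we have $\beta=dh$ and $f-\xi_v=h\cup\kappa_i$. Therefore
$$\Gamma_v=h\cup d\varepsilon_{ij}+dh\cup\varepsilon_{ij}=d(h\cup\varepsilon_{ij}),$$
and the invariant is zero.

iii) $v\in\{q_1,q_2\}$. Choose $G_v$ with $\rho(G_v)=\langle\iota\rangle$. Then $\kappa_j$ and $\varepsilon_{ij}$ vanish on $G_v$, so $\Gamma_v=0$.

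iv) $v=q_0$. Choose $G_v$ so that Frobenius maps to $h_0$. On $G_v$ we have $\omega=1$, $\kappa_j=0$ and $\varepsilon_{ij}=z_{ij}\eta$, where $\eta:G_v\to\F_5$ is the unramified character sending Frobenius to $1$. Hence the invariant is $z_{ij}c_0$, with $c_0:=\inv_v(\beta\cup\eta)$. The Tate parameter has valuation $v_{q_0}(\Delta)=1$, so $E[5]$ is ramified at $q_0$. Thus $\beta$ restricts to a ramified character of $G_v$, and $c_0\neq0$ by local duality.
\end{proof}

\begin{prop}\label{prop:structure}
Write $r=2n+e$ with $e\in\{0,1\}$. Then
$$s(E)=s(E')=e,\qquad\Sha_0(E)=0,\qquad\Sha_0(E')\simeq(\Z/5\Z)^{2n}.$$
\end{prop}

\begin{proof}
The class $\delta(T)$ lies in the kernel of the pairing. By Lemma~\ref{lemma:selmer} and Proposition~\ref{prop:pairing}, the pairing has rank $2n$ and its kernel has dimension $1+e$. As $\Sel^\phi(E)=0$, Theorem~\ref{thm:CT} and (\ref{eq:selmer}) give $\dim\Sel^5(E)=1+e$. Then (\ref{eq:dimension}) reads $e=s(E)+\dim\Sha_0(E)[5]$. The last term is even, so $\Sha_0(E)=0$ and $s(E)=e$. The corank is an isogeny invariant, hence $s(E')=e$.

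We claim that $\Sel^{\hat\phi}(E')\to\Sha_0(E')$ is surjective. Let $x\in\Sha(E')[5^\infty]$. The group $\Sha(E)[5^\infty]$ is divisible, so it contains an element $y$ with $\hat\phi x=5y=\hat\phi\phi y$. Then $x-\phi y$ is killed by $\hat\phi$, while $\phi y$ lies in a divisible subgroup. The claim now follows from (\ref{eq:sha}).

The pairing on $\Sha_0(E')$ is nondegenerate. Hence $\Sha_0(E')$ is the quotient of $\Sel^{\hat\phi}(E')$ by the kernel of the pairing, which is an $\F_5$-vector space of dimension $2n$.
\end{proof}

\section{Existence of admissible pairs}\label{section:existence}

We prove that there are infinitely many admissible pairs. We first restate the problem in terms of two prime elements of $K$. We then count solutions with $\Lambda$ replaced by $\Lambda_R$, and show that the replacement causes a negligible error. Implied constants may depend on the data fixed in Section~\ref{section:heisenberg}.

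\subsection{Reduction to prime elements of $\Q(\sqrt5)$}

The ring of integers $\OK=\Z[\theta]$ of $K$, where $\theta=(1+\sqrt5)/2$, is a principal ideal domain. The unit $u:=\theta^5=3+5\theta$ satisfies $\Nm(a-bu)=D(a,b)$ and $5\OK\subset\Z[u]$. Let $\pi_0\in\OK$ be a prime element above the split prime $q_0$, and put $m:=30b_0^2q_0$. We define $\Q$-linear forms $\ell_1,\ell_2:K\to\Q$ by
\begin{equation}\label{eq:forms}
\pi_0\gamma=\ell_1(\gamma)-b_0\ell_2(\gamma)u.
\end{equation}
They give an isomorphism $\OK[1/m]\simeq\Z[1/m]^2$. Their kernels are spanned by $u/\pi_0$ and $1/\pi_0$, which are units of $\OK[1/m]$.

\begin{lemma}\label{lemma:class}
There is $\gamma_0\in\OK$ prime to $m$ with the following property. If $\gamma\equiv\gamma_0\bmod m$, then $\ell_1(\gamma)$ and $\ell_2(\gamma)$ are integers prime to $m$, and $\ell_1(\gamma)$ is not a fifth power modulo $q_0$.
\end{lemma}

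\begin{proof}
Since $\OK/\pi_0^2=\Z/q_0^2$, there are integers $k_1\equiv k_2\equiv1\bmod6b_0$ such that $k_1$ is not a fifth power modulo $q_0$ and $\pi_0$ divides $\alpha:=k_1-b_0k_2u$ exactly once. Both $k_i$ are then prime to $m$. The element $\alpha$ is not divisible by $2$, $3$ or $q_0$, and $\Nm\alpha\equiv1\bmod b_0$. As $2$ and $3$ are inert, $\gamma_0:=\alpha/\pi_0$ is prime to $m$.

If $\gamma\equiv\gamma_0\bmod m$, then $\pi_0\gamma-\alpha\in6b_0^2q_0\Z[u]$. Hence $\ell_i(\gamma)\in k_i+6b_0q_0\Z$ for $i=1,2$.
\end{proof}

\begin{defi}
For $\gamma_1\in\OK$ prime to $m$, let $\mathcal{A}(\gamma_1)$ be the set of $\pi\equiv\gamma_1\bmod m$ such that $|\Nm\pi|$ is prime and the Frobenius class of $(\pi)$ in $\Gal(\Omega/K)$ contains $\iota$.
\end{defi}

\begin{lemma}\label{lemma:reduction}
Let $\pi\in\mathcal{A}(\gamma_0)$ and $\varpi\in\mathcal{A}(1)$ with $|\Nm\pi|\neq|\Nm\varpi|$. If $|\ell_1(\pi\varpi)|$ and $|\ell_2(\pi\varpi)|$ are primes, then $(a,b):=(\ell_1(\pi\varpi),b_0\ell_2(\pi\varpi))$ is admissible.
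\end{lemma}

\begin{proof}
By (\ref{eq:forms}), $|D(a,b)|=q_0|\Nm\pi||\Nm\varpi|$, which gives condition iii). This number is squarefree, so $a$ and $b$ are coprime. Conditions i) and ii) now follow from Lemma~\ref{lemma:class}.
\end{proof}

\subsection{Distribution in residue classes}

Let $\gamma_1\in\{\gamma_0,1\}$. Since $\Nm\gamma_1\equiv\pm1\bmod5$, we can choose an open quadrant of $K\otimes\R=\R^2$ on which the sign of the norm is congruent to $-\Nm\gamma_1$ modulo $5$. Fix a nonzero smooth function $V\geq0$ with compact support in this quadrant. For large $X$ we define
$$w(\pi):=V(\pi/X)\log|\Nm\pi|\quad\text{if }\pi\in\mathcal{A}(\gamma_1),\qquad w(\pi):=0\quad\text{otherwise.}$$
The next lemma is a form of the prime number theorem for Hecke characters. We write $\Phi(d):=\#(\OK/d)^\times$.

\begin{lemma}\label{lemma:distribution}
There are constants $C,c>0$, and for each large $X$ an integer $d_*\geq(\log X)^{10}$, with the following property. If $d\leq\exp((\log X)^{1/4})$ is prime to $m$ and $\alpha\in(\OK/d)^\times$, then
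$$\sum_{\pi\equiv\alpha\bmod d}w(\pi)=\frac{CX^2}{\Phi(d)}\big(1+O(1_{d_*\mid d})\big)+O\big(X^2e^{-c\sqrt{\log X}}\big).$$
\end{lemma}

\begin{proof}
Let $L\subset\Omega$ be the fixed field of $\iota$. Suppose that $\pi\equiv\gamma_1\bmod m$ lies in the chosen quadrant and that $|\Nm\pi|$ is prime. Then $|\Nm\pi|\equiv-1\bmod5$, so the Frobenius of $(\pi)$ is nontrivial. It therefore fixes a coset in $\Gal(\Omega/K)/\langle\iota\rangle$ if and only if it is conjugate to $\iota$. In that case the number $n_0$ of fixed cosets does not depend on $\pi$, and these cosets correspond to the degree one primes of $L$ above $\pi$. Up to an error $O(X\log X)$ from primes of higher degree, our sum is thus
$$\frac1{n_0}\sum_{\mathfrak P}\Psi(\Nm_{L/K}\mathfrak P)\log\Nm\mathfrak P,\qquad\text{where}\quad\Psi(\mathfrak a):=\sum_{\substack{(\gamma)=\mathfrak a\\\gamma\equiv\gamma_1\bmod m\\\gamma\equiv\alpha\bmod d}}V(\gamma/X).$$

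We apply Fourier and Mellin inversion to $\Psi$ on the group $\big((\OK/md)^\times\times(\R^\times)^2\big)/\OK^\times$. This expresses the sum through the logarithmic derivatives of the functions $L(s,\chi\circ\Nm_{L/K})$, where $\chi$ runs through the Hecke characters of $K$ modulo $md$, normalized to be trivial on the diagonal $\R_{>0}$. The weights are $O(1/\Phi(d))$, and they decay faster than any power of the archimedean parameters of $\chi$ and of $\operatorname{Im}s$.

By Lemma~\ref{lemma:surjective}, and since $\zeta\notin L$, the extension $L/K$ has no nontrivial abelian subextension. So $\chi\mapsto\chi\circ\Nm_{L/K}$ is injective. In particular, only $\chi=1$ gives a pole, and it contributes $CX^2/\Phi(d)$ with $C>0$.

We now use the classical zero-free region and the theorems of Landau--Page and Siegel for Hecke $L$-functions of the fixed field $L$; see \cite{Mit56} and \cite[\S5.10]{IK04}. Shifting the contour gives the error $O(X^2e^{-c\sqrt{\log X}})$, except for at most one real zero, which is greater than $1-O(1/\sqrt{\log X})$. This zero belongs to a single primitive character $\chi_*$, independent of $d$, and it contributes $O(X^2/\Phi(d))$.

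Let $d_*$ be the least positive integer in the prime-to-$m$ part of the conductor of $\chi_*$. The exceptional term occurs only if $d_*\mid d$, and Siegel's theorem gives $d_*\geq(\log X)^{10}$ for large $X$. If there is no exceptional character, we take $d_*=\lceil X\rceil$.
\end{proof}

Let $Y:=(\log X)^6$. We apply Lemma~\ref{lemma:distribution} with $\gamma_1=1$, $d=1$ and $Y$ in place of $X$. Each prime equals $|\Nm\varpi|$ for only $O(1)$ elements $\varpi$ with $V(\varpi/Y)\neq0$. Hence there is a set $B\subset\mathcal{A}(1)$ of elements of size $O(Y)$ in $\R^2$, with distinct values of $|\Nm\varpi|$, such that
$$\#B\geq(\log X)^{10}.$$
From now on $w$ denotes the weight attached to $\gamma_1=\gamma_0$. For functions $g_1,g_2:\Z\to\R$ we put
$$S(g_1,g_2):=\sum_{\varpi\in B}\sum_\pi w(\pi)\,g_1(\ell_1(\pi\varpi))\,g_2(\ell_2(\pi\varpi)).$$

The support of $w$ lies in a box $\mathcal{K}:=\{\gamma_0+m(x+y\theta)\mid x,y\in\Z,\ |x|,|y|\leq X'\}$ with $X'\asymp X$. Choose an integer $M\asymp XY$ such that $|\ell_i(\gamma\varpi)|\leq M$ for all $\gamma\in\mathcal{K}$, $\varpi\in B$ and $i=1,2$. We put $R:=\exp((\log M)^{1/10})$.

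\subsection{The main term}

\begin{lemma}\label{lemma:main}
We have $S(\Lambda_R,\Lambda_R)\gg X^2\,\#B$.
\end{lemma}

\begin{proof}
Fix $\varpi\in B$. We sift the integers $\ell_1(\pi\varpi)\ell_2(\pi\varpi)$, weighted by $w(\pi)$, by the primes $p<R$. By Lemma~\ref{lemma:class} we may omit the primes dividing $m$, so $p\geq7$.

Let $g(p)$ be the proportion of $\alpha\in(\OK/p)^\times$ with $\ell_1(\alpha\varpi)\ell_2(\alpha\varpi)\equiv0\bmod p$, and extend $g$ multiplicatively. Modulo $p$, the kernel of each $\ell_i$ is a line spanned by a unit. If $p\neq|\Nm\varpi|$, it follows that $g(p)\leq2(p-1)/\Phi(p)\leq2/(p-1)$. If $p=|\Nm\varpi|$, then $\alpha\varpi$ is neither zero nor a unit in $\OK/p$, so $g(p)=0$. The sieve thus has dimension at most $2$, uniformly in $\varpi$.

We apply the fundamental lemma \cite[Lemma~6.3]{IK04} with level $R^k$, where $k$ is a large absolute constant. Its main term is at least
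$$\tfrac12CX^2\prod_{p<R,\ p\nmid m}(1-g(p))\gg X^2(\log R)^{-2}.$$
By Lemma~\ref{lemma:distribution}, the remainder for a modulus $d\leq R^k$ is $O\big(d^2X^2e^{-c\sqrt{\log X}}+1_{d_*\mid d}\,g(d)X^2\big)$. Since $g(d)\ll d^{-1/2}$ for squarefree $d$, the sum of the remainders is
$$\ll R^{3k}X^2e^{-c\sqrt{\log X}}+X^2d_*^{-1/2}\prod_{p<R,\ p\nmid m}(1+g(p))\ll X^2(\log X)^{-4}.$$
The sifted sum is therefore $\gg X^2(\log R)^{-2}$. The nonzero value of $\Lambda_R$ is $\asymp\log R$, so each $\varpi$ contributes $\gg X^2$ to $S(\Lambda_R,\Lambda_R)$.
\end{proof}

\subsection{The error term}

\begin{lemma}\label{lemma:error}
We have $S(\Lambda,\Lambda)-S(\Lambda_R,\Lambda_R)\ll X^2(\log X)^{-2}\,\#B$.
\end{lemma}

\begin{proof}
The difference equals $S(\Lambda-\Lambda_R,\Lambda)+S(\Lambda_R,\Lambda-\Lambda_R)$. So it suffices to bound $S(g_1,g_2)$ when $g_1,g_2$ are supported on $[-M,M]$, both are $O(\log X)$, and one of them agrees there with $\Lambda-\Lambda_R$. The Cauchy--Schwarz inequality in $\pi$ gives
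\begin{equation}\label{eq:cauchy}
S(g_1,g_2)^2\ll X^2(\log X)^2\sum_{\varpi,\varpi'\in B}|J(\varpi,\varpi')|,
\end{equation}
where
$$J(\varpi,\varpi'):=\sum_{\gamma\in\mathcal{K}}g_1(\ell_1(\gamma\varpi))\,g_2(\ell_2(\gamma\varpi))\,g_1(\ell_1(\gamma\varpi'))\,g_2(\ell_2(\gamma\varpi')).$$
Trivially $J(\varpi,\varpi)\ll X^2(\log X)^4$.

Let $\varpi\neq\varpi'$. In the coordinates $x,y$ of $\mathcal{K}$, the four arguments are affine forms $\psi_1,\dots,\psi_4$ over $\Z$ whose linear coefficients are $O(Y)$. The kernels of their linear parts are the rational lines spanned by
$$\frac{u}{\pi_0\varpi},\qquad\frac{1}{\pi_0\varpi},\qquad\frac{u}{\pi_0\varpi'},\qquad\frac{1}{\pi_0\varpi'}.$$
These lines are distinct, because $u\notin\Q$ and $|\Nm(\varpi/\varpi')|$ is not a square. Hence the determinant of any two linear parts is a nonzero integer of size $O(Y^2)$.

Choose a prime $N\in[4M,8M]$. The linear parts remain pairwise independent modulo $N$. We regard $g_1,g_2$ as functions on $\Z/N\Z$ and the square $|x|,|y|\leq X'$ as a subset of $(\Z/N\Z)^2$. This does not change $J$, since $|\psi_j|\leq M$ on the square.

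The indicator function of the square is a linear combination of additive characters, with coefficients of total absolute value $O((\log N)^2)$. Up to a constant of modulus $1$, each such character is a product of a character of $\psi_1$ and a character of $\psi_2$. We absorb these into the first two factors, which preserves their norms. Lemma~\ref{lemma:neumann}, and Theorem~\ref{thm:leng} applied to the two halves of $[-M,M]$, now give
$$J(\varpi,\varpi')\ll_AN^2(\log X)^{5-A}\ll X^2(\log X)^{17-A}.$$
We take $A=23$. As $\#B\geq(\log X)^{10}$, the right side of (\ref{eq:cauchy}) is
$$\ll X^4(\log X)^6\,\#B+X^4(\log X)^{-4}(\#B)^2\ll X^4(\log X)^{-4}(\#B)^2,$$
and the lemma follows.
\end{proof}

\begin{prop}\label{prop:existence}
There are admissible pairs $(a,b)$ with $|a|$ arbitrarily large.
\end{prop}

\begin{proof}
By Lemmas~\ref{lemma:main} and \ref{lemma:error}, $S(\Lambda,\Lambda)\gg X^2\,\#B$ for large $X$. For fixed $\varpi$, the pair $(\ell_1(\pi\varpi),\ell_2(\pi\varpi))$ determines $\pi$. There are $O(M^{3/2})$ pairs in $[-M,M]^2$ in which the absolute value of some entry is a proper prime power or is at most $M^{1/2}$. They contribute $O(M^{3/2}(\log X)^3\,\#B)$, which is negligible.

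Hence there are $\pi$ with $w(\pi)>0$ and $\varpi\in B$ such that both $|\ell_i(\pi\varpi)|$ are primes greater than $M^{1/2}$. Moreover $|\Nm\pi|\asymp X^2$, while $|\Nm\varpi|\ll Y^2$. We conclude by Lemma~\ref{lemma:reduction}.
\end{proof}

\section{Applications}\label{section:applications}

We combine Propositions~\ref{prop:structure} and \ref{prop:existence}. For an admissible pair, both $E_{a,b}$ and $E'_{a,b}:=E_{a,b}/\langle T\rangle$ are semistable, and the prime $|a|$ divides the denominators of their $j$-invariants. So for each $r$, each of the two families contains infinitely many $j$-invariants.

\begin{teor}\label{thm:rank0}
For every $n\geq 0$ there are infinitely many semistable elliptic curves $E$ over $\Q$, with distinct $j$-invariants, such that $E(\Q)$ is finite and $\Sha(E)[5^\infty]\simeq(\Z/5\Z)^{2n}$.
\end{teor}

\begin{proof}
If $s(E)=0$, then $E(\Q)$ is finite and $\Sha(E)[5^\infty]=\Sha_0(E)$. For $n\geq1$ we take $r=2n$ and the curves $E'_{a,b}$. For $n=0$ we take $r=2$ and the curves $E_{a,b}$.
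\end{proof}

\begin{teor}\label{thm:rank1}
For every $n\geq 0$ there are infinitely many semistable elliptic curves $E$ over $\Q$, with distinct $j$-invariants, such that $s(E)=1$ and $\Sha_0(E)\simeq(\Z/5\Z)^{2n}$.
\end{teor}

\begin{proof}
We take $r=2n+1$ and the curves $E'_{a,b}$.
\end{proof}

\begin{coro}\label{coro:torsion}
There are infinitely many elliptic curves $E$ over $\Q$ with $E(\Q)\simeq\Z/5\Z$ and $\Sha(E)[5]=0$.
\end{coro}

\begin{proof}
Take $r=2$ and $E=E_{a,b}$, so that $E(\Q)$ is finite and $\Sha(E)[5]=0$. The curve has good reduction at $3$. Hence $E(\Q)$ embeds in $E(\F_3)$, which has at most $7$ elements.
\end{proof}

\begin{remark}
The preprint \cite{OAI26} announces the following theorem: if the $p^\infty$-Selmer group of an elliptic curve over $\Q$ has corank $e\leq1$ for some prime $p$, then its analytic and Mordell--Weil ranks equal $e$ and its Tate--Shafarevich group is finite. We have not used this result. Granting it, the curves in Theorems~\ref{thm:rank0} and \ref{thm:rank1} have finite $\Sha$, so every even power of $5$ is the exact power of $5$ dividing $\#\Sha(E)$ for infinitely many curves of rank $0$ and infinitely many of rank $1$.
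\end{remark}

\begin{remark}\label{remark:limits}
To prescribe groups with elements of order $25$, one would need to control the higher Cassels--Tate pairings, and our computation only gives the first one. For curves with a point of order $7$, the form $D(a,b)$ is replaced by an irreducible binary cubic form. Its values are norms from a plane in a cubic field. This plane is not closed under multiplication, so the argument of Section~\ref{section:existence} does not apply.
\end{remark}

\end{document}
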